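\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\mV}{\mathcal V}
\newcommand{\mL}{\mathcal L}
\newcommand{\mF}{\mathcal F}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{The Zariski closure of the local systems of geometric origin}
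\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective complex variety. We show that the Zariski closure of any set of rank $r$ local systems of geometric origin on $X$ is a finite union of finite images of algebraic tori. No bound is imposed on the coefficient fields. We deduce a large image theorem for monodromy modulo $p$ that is uniform in the coefficient field. The proof uses the twistor family of harmonic metrics and Zhang's inequality on successive minima.
\end{abstract}
\maketitle

\section{Introduction}
We first fix some notation.

\begin{setup}\label{setup}
Let $X$ be a smooth connected projective variety over $\bC$ and let $r\geq1$. Let $M(X,r)$ be the character variety, an affine variety over $\bQ$ whose complex points are the semisimple representations $\pi_1(X)\to\GL_r(\bC)$ up to conjugacy. Multiplying the Higgs field by $t>0$ defines a homeomorphism $\varphi_t$ of $M(X,r)(\bC)$. The fixed points of this flow are the local systems underlying a polarizable complex variation of Hodge structure (VHS) \cite{Sim92}. We call a point \emph{special} if it is given by a semisimple representation $\pi_1(X)\to\GL_r(\overline\bZ)$ all of whose Galois conjugates underlie a VHS.
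\end{setup}

\begin{thm}\label{main}
In Setup \ref{setup}, let $Z\subset M(X,r)_\bC$ be an irreducible closed subvariety of dimension $n$ in which the special points are Zariski dense. Then there is a finite surjective morphism $\psi\colon(\bC^*)^n\to Z$ such that
\[\varphi_t\big(\psi(e^{y+ix})\big)=\psi(e^{ty+ix})\qquad(x,y\in\bR^n,\ t>0).\]
The points of $Z$ underlying a VHS are exactly those of $\psi((S^1)^n)$, and either all or none of them are unitary.
\end{thm}

Every local system of geometric origin is special. So \emph{the Zariski closure of any set of rank $r$ local systems of geometric origin on $X$ is a finite union of finite images of tori}. In particular, a closed subvariety of $M(X,r)$ receiving no nonconstant morphism from $\mathbb G_m$ contains only finitely many of them. In rank one the special points are the torsion characters, so this is a nonabelian statement of Manin--Mumford type. It has the following consequences.

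\begin{cor}\label{big}
In Setup \ref{setup}, the following hold.
\begin{enumerate}
\item The Zariski closure of the special points with infinite monodromy contains no virtually abelian representation.
\item There is an integer $N=N(X,r)\geq1$ with the following property. If $\rho$ is special with infinite image and $\mathfrak p\subset\overline\bZ$ is a maximal ideal over a prime $p\nmid N$, then the image of $(\rho\bmod\mathfrak p)^{\mathrm{ss}}$ has order divisible by $p$.
\end{enumerate}
\end{cor}

\begin{cor}\label{nondense}
If $X$ is a curve of genus at least $2$ and $r\geq2$, then the local systems of geometric origin are not Zariski dense in $M(X,r)$.
\end{cor}

Deligne \cite{Del87} proved that there are finitely many special points with coefficients in a number field of bounded degree. Litt \cite{Lit21} and Krishnamoorthy--Yang--Zuo \cite{KYZ20} proved $\ell$-adic and crystalline analogs, again for fixed coefficients. Finiteness fails when the coefficients vary. The last sections of \cite{KYZ20} discuss a conjecture of Sun--Yang--Zuo, which predicts that torsion points govern this failure for one family of rank two local systems on $\mathbb P^1$ minus four points. Lam--Litt \cite{LL23} and Yang--Zuo \cite{YZ23} determined the geometric members of that family. They are dense in the Cayley cubic $\mathbb G_m^2/\{\pm1\}$. Theorem \ref{main} says that on a projective variety, in every rank, tori are the only possibility.

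Esnault--Kerz \cite{EK23} and Budur--Wang \cite{BW20} conjectured that local systems of geometric origin are Zariski dense. Landesman--Litt \cite{LL24} disproved this for very general curves in low rank, and Lam \cite{Lam22} gave further counterexamples in rank two. Corollary \ref{nondense} includes curves over $\overline\bQ$.

We do not prove that the special points of $Z$ are the images of torsion points, and we do not treat open varieties.

The strategy is modeled on the work of Ullmo and Zhang \cite{Ull98,Zha98}. We construct a nef height for which the special points are small. Their density then forces equality in a differential inequality, and equality makes $Z$ flat for Hitchin's metric. The main new ingredient is that inequality, Proposition \ref{ineq}. It lets us work on an arbitrary subvariety $Z$, which is not known in advance to be compatible with Hodge theory in any way. The paper is laid out as follows.
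\begin{itemize}
\item Section \ref{prelim} collects the results that we quote.
\item Section \ref{proof} proves Theorem \ref{main} and its corollaries.
\item Section \ref{open} shows that Corollary \ref{big} fails for open varieties.
\item Section \ref{spec} states a conjecture on torsion points.
\end{itemize}

\section{Preliminaries}\label{prelim}
Let $C$ be a compact Riemann surface, possibly disconnected, whose components have genus at least $2$. Fix a rank on each component. Let $M$ be the product of the corresponding reduced character varieties, and let $M^s$ be the locus where every factor is irreducible.

Given a flat bundle $(V,\nabla)$ with a Hermitian metric, write $\nabla=D+\Phi$, where $D$ is unitary and $\Phi=\theta+\theta^*$ with $\theta$ of type $(1,0)$. We write $a=a'+a''$ for the type decomposition of an $\End V$-valued $1$-form, and put $\langle a,b\rangle=\int_C\tr(a\wedge *b^*)$. The \emph{energy} $E(z)$ of $z\in M(\bC)$ is the minimum of $\|\Phi\|^2$ over all metrics, attained at the harmonic metric. Equivalently, it is the least Dirichlet energy of an equivariant map to the space of Hermitian metrics, in which distance is the Euclidean norm of the vector of logarithmic singular values. We write $\ddb f(Y)$ for the Levi form of $f$ on a tangent vector $Y$.

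We use the following facts. For (H1) and (H2), see \cite{Hit87,Cor88,Sim92,Sim94}.
\begin{itemize}
\item[(H1)] The function $E$ is continuous, proper and additive in direct sums. It vanishes exactly at the unitary points. The fixed locus $\mV$ of $(\varphi_t)$ is compact, and $E$ increases strictly along every other orbit. For harmonic metrics, the Bochner formula gives $\sup|\Phi|+\|[\theta,\theta^*]\|=O(\sqrt E)$. Hence $\log|f|\leq C_f(1+\sqrt E)$ for every regular function $f$ on $M$.

\item[(H2)] The manifold $M^s$ is real analytic and hyperk\"ahler. Let $J$ be its Betti complex structure, $\omega$ the corresponding K\"ahler form, and $I$ the Dolbeault complex structure. A tangent vector $Y$ has a harmonic representative $a_Y$, with $a_{JY}=ia_Y$ and $|Y|^2=\|a_Y\|^2=2\ddb E(Y)$. The generator $t\partial_t$ of $\varphi_t$ is $v=\frac12\grad E$, and $a_v$ is the harmonic projection of $\Phi$. The set $\mV\cap M^s$ is an $\omega$-isotropic submanifold on which $E$ is locally constant.

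\item[(H3)] For $z\in M^s$ and $\lambda>0$, there is a unique solution $x_\lambda(z)=(D,\theta)$ of Hitchin's equations, viewed as a point of $M^s$, such that $D+\lambda^{-1}\theta+\lambda\theta^*$ represents $z$. The moduli space $M^s_{\mathrm{Hod}}$ of stable $\lambda$-connections is a smooth quasi-projective $\mathbb G_m$-variety. It is diffeomorphic to the part $M^s\times\bC$ of the twistor space, with $\lambda\cdot z$ corresponding to $(x_\lambda(z),\lambda)$ \cite[\S4]{Sim97}, \cite{Moc09}. Replacing $C$ by its conjugate replaces $x_\lambda$ by $x_{1/\lambda}$ and $I$ by $-I$.

\item[(H4)] Consider harmonic bundles of fixed rank on a disc. Suppose that the eigenvalues of $\theta$ are $O(d)$ and lie within $d/100$ of a finite set of constants whose minimal distance is $d\geq1$. Then on a smaller disc $|\theta|=O(d)$, and the spectral projector $P$ of each cluster satisfies $|P-P^*|+|\nabla P|=O(e^{-\eps d})$, with uniform constants \cite[\S2]{Moc16}.
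\end{itemize}

We also need two results of Arakelov theory. Sums over the places $\nu$ of a number field carry the usual normalized weights.
\begin{itemize}
\item[(A1)] Let a reductive group $G/\bZ$ act on a lattice $\mathsf H$ whose Hermitian norm is invariant under a maximal compact subgroup. The ample $\bQ$-line bundle $\mathcal O(1)$ on $\mathbb P(\mathsf H)/\!\!/G$ has a continuous semipositive quotient metric. The image of a semistable point $[T]$ has height $\sum_\nu\inf_{\gamma\in G(\bC_\nu)}\log\|\gamma T\|_\nu$, and $\gamma=1$ attains the infimum for almost all $\nu$. This is due to Burnol and Zhang; see \cite{Zha96} and \cite[\S1.1]{Mac14}.

\item[(A2)] Let $\overline L$ be an ample line bundle with a smooth semipositive metric on a projective arithmetic variety of dimension $n+1$. Suppose that all algebraic points have nonnegative height. Then all effective cycles have nonnegative height, and $\overline L^{\,n+1}\leq(n+1)\deg(L_\bQ)\liminf h_{\overline L}(z_i)$ for every generic sequence $(z_i)$ \cite[\S5]{Zha95}.
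\end{itemize}
We use basic pluripotential theory freely \cite{BT82}, \cite[Ch.~III]{Dem}, and abbreviate plurisubharmonic to psh.

\section{The proof}\label{proof}

\subsection{Reduction to curves}
We will prove the following statement about the variety $M$ of Section \ref{prelim}.

\begin{thm}\label{curve}
Let $Z\subset M_\bC$ be an irreducible closed subvariety of dimension $n\geq1$ that meets $M^s$ and has Zariski dense special points. Then there are a lattice $\Lambda\subset\bR^n$, a constant $c\geq0$ and a finite surjective morphism $\psi\colon\bC^n/\Lambda\cong(\bC^*)^n\to Z$ such that
\[E(\psi(x+iy))=c+|y|^2,\qquad\varphi_t\psi(x+iy)=\psi(x+ity).\]
\end{thm}

\begin{lem}
Theorem \ref{curve} implies Theorem \ref{main}.
\end{lem}
\begin{proof}
The case $n=0$ is trivial. By the Lefschetz theorem, there is a map to $X$ from a curve $C_0$ of genus at least $2$ that is surjective on fundamental groups. It embeds $M(X,r)$ in $M(C_0,r)$ as a closed subvariety, compatibly with $\varphi_t$ and with special points.

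Let $r=\sum r_i$ be the decomposition type of a general point of $Z$. The direct sum map $\prod M(C_0,r_i)\to M(C_0,r)$ is proper by (H1), hence finite. Some component $Z'$ of the preimage of $Z$ maps onto $Z$ and meets $M^s$. Summands of special points are special, so Theorem \ref{curve} applies to $Z'$. Its two formulas show that the fixed points of $Z$ are the images of the points with $y=0$, and that they are unitary exactly when $c=0$.
\end{proof}

Fix $Z$ as in Theorem \ref{curve}. It is defined over $\overline\bQ$, and its finitely many Galois conjugates satisfy the same hypotheses. Let $Z^\circ=Z^{\mathrm{reg}}\cap M^s$, a connected K\"ahler manifold. By (H2), the real analytic set $Z^\circ\cap\mV$ has dimension at most $n$. Call $\rho\in Z^\circ\cap\mV$ \emph{good} if this set is an $n$-dimensional submanifold near $\rho$. It is then Lagrangian, hence maximally totally real.

Choose a generic sequence $(z_i)$ of special points of $Z$ such that the uniform probability measures on their Galois orbits converge to a measure $\mu$ on $\mV$.

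\begin{lem}\label{good}
Almost every point for $\mu$ is a good point of a conjugate of $Z$, and every conjugate has good points.
\end{lem}
\begin{proof}
Let $A$ be the image of the closed polydisc of radius $1/2$ under a holomorphic map to $M(\bC)$ defined near the closed unit polydisc of $\bC^{n-1}$. We show that $\mu(A)=0$.

Choose $n$ trace functions that are algebraically independent on $Z$. Consider the $2^{d^{n+1}}$ polynomials in them of degree less than $d$ in each variable, with integer coefficients in $[0,2^d)$. They are bounded by $e^{C_1d}$ on $\mV$ and on the unit polydisc. Fix $m$. There are $O(d^{n-1})$ Taylor coefficients of order less than $md$. For large $d$, the pigeonhole principle gives a nonzero difference $f$ of two such polynomials for which all these coefficients are at most $2^{-md}$ in absolute value. Then $\log|f|\leq(C_1-m\log2+o(1))d$ on $A$.

For large $i$, the number $f(z_i)$ is a nonzero algebraic integer. Hence $\int\log|f|\,d\mu\geq0$, by upper semicontinuity. This gives $\mu(A)\,m\log2\leq C_1$ for every $m$, so $\mu(A)=0$.

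Countably many such sets $A$ cover any algebraic subvariety of dimension less than $n$, and any real analytic submanifold of real dimension less than $n$. This proves the first claim. Each conjugate contains a fixed positive proportion of every Galois orbit, so it has positive mass. This proves the second.
\end{proof}

\subsection{A plurisubharmonic function}
We need a psh function on $Z^\circ$ that vanishes at the good points and is at least $\sqrt E-o(1)$ at infinity. To build it, we add a Wess--Zumino term to the energy (compare \cite{Hit02}). The construction is analogous to the isoperimetric description of renormalized volume in \cite{VV21}.

For $k\in(-1,1)$, put
\[\lambda=\sqrt{\tfrac{1-k}{1+k}},\qquad\mL=(1-k^2)\partial_k^2-2k\partial_k+2,\qquad Q(k)=k\operatorname{artanh}k-1.\]
We view $k$ as the height function on the unit sphere, so that $\mL=\Delta_{S^2}+2$. One has $\mL Q=0$ and $Q-kQ'=-1/(1-k^2)$.

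\begin{prop}\label{ineq}
There is a real analytic function $F$ on $M^s\times(-1,1)$, even in $k$, with $F(z,k)\leq F(z,0)=E(z)$ and
\begin{align}
(1-k^2)(F-k\partial_kF)&=\tfrac12\big(E(x_\lambda(z))+E(x_{1/\lambda}(z))\big),\label{F1}\\
\ddb F(Y)&=\tfrac14\big(|dx_\lambda Y|^2+|dx_{1/\lambda}Y|^2\big),\label{F2}\\
|\partial F(Y)|^2&\leq\mL F\cdot\ddb F(Y).\label{F3}
\end{align}
Moreover $\mL F\geq0$, and $\mL F(z,0)\geq2|v|^2$.
\end{prop}
\begin{proof}
Fix a smooth Hermitian bundle $V$, and consider pairs $(\nabla_+,\nabla_-)$ of isomorphic irreducible flat connections on it. Up to unitary gauge, such a pair is a point $z\in M^s$ with two metrics $h_\pm$. Put
\[\vartheta(a)=\langle a'',\theta^*\rangle-\langle a',\theta\rangle=-i\int_C\tr(a\wedge\Phi).\]
On the space of flat connections, $2\re\vartheta$ is basic for the unitary gauge group. Its differential is $(a,b)\mapsto-2\im\int\tr(a\wedge b)$, which is pulled back from $M^s$. So $2\re(\vartheta_+-\vartheta_-)$ is closed. It vanishes on the locus $h_+=h_-$, which is a deformation retract. It is therefore $dW$ for a unique function $W$ vanishing on that locus. Set
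\[\mF=\tfrac12\big(\|\Phi_+\|^2+\|\Phi_-\|^2+kW\big).\]

On pairs of $1$-forms, define an inner product and an antilinear operator by
\[(a,b)=\tfrac14\sum_\pm\big((1\mp k)\langle a'_\pm,b'_\pm\rangle+(1\pm k)\langle a''_\pm,b''_\pm\rangle\big),\qquad
(\star b)_\pm=\pm\frac{(1\mp k)(b'_\pm)^*-(1\pm k)(b''_\pm)^*}{\sqrt{1-k^2}}.\]
Write $\|\cdot\|_k$ for the norm, and $\Phi=(\Phi_+,\Phi_-)$. Since $\Phi$ varies by $(a+a^*)/2$, differentiation gives
\begin{equation}\label{var}
\partial\mF(a)=2(a,\Phi),\qquad\ddb\mF(a)=\|a\|_k^2,\qquad\partial(\partial_k\mF)(a)=\frac{2(a,\star\Phi)}{\sqrt{1-k^2}}.
\end{equation}

For fixed $z$, the second formula shows that $\mF$ is geodesically convex in $h_\pm$, and strictly so modulo scalars. By the first, $h_+$ is critical if and only if $(1+k)\theta-(1-k)\theta^*$ is $\nabla$-closed, that is, $\bar\partial\theta=-k[\theta,\theta^*]$. This says that
\[\big(D-k\theta+k\theta^*,\ \sqrt{1-k^2}\,\theta\big)\]
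solves Hitchin's equations, and this solution is $x_\lambda(z)$. The same holds for $h_-$ with $-k$ in place of $k$. By (H3), the minimum $F=\min_{h_\pm}\mF$ is therefore attained. It is real analytic by the implicit function theorem. Exchanging $h_\pm$ shows that it is even, and taking $h_+=h_-$ shows that $F\leq E$.

At the minimum,
\[2(F-k\partial_kF)=\|\Phi_+\|^2+\|\Phi_-\|^2=4\|\Phi\|_k^2,\]
which gives \eqref{F1}. Let $a$ be the pair of closed forms that represents $Y$ and is orthogonal to the exact pairs. The mixed second derivatives of $\mF$ in $a$ and the metrics vanish by \eqref{var}, so $\ddb F(Y)=\|a\|_k^2$. In terms of the two solutions of Hitchin's equations, this is \eqref{F2}.

Decompose pairs of forms orthogonally into exact, harmonic and coexact parts, where coexact means orthogonal to all closed pairs. The operator $\star$ is an isometry with $\star^2=-1$, and
\[(a,b)=\tfrac i4\sqrt{1-k^2}\sum_\pm\pm\int_C\tr\big(a_\pm\wedge(\star b)_\pm\big).\]
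So $\star$ exchanges the exact and coexact parts. At the minimum $\Phi_{\mathrm{ex}}=0$.

In the direction of a pair $\xi$ of Hermitian endomorphisms, the Hessian of $\mF$ is $4\|\nabla\xi\|_k^2$. Since $\mF$ is affine in $k$, we obtain
\[(1-k^2)\partial_k^2F=-\sup_\xi\frac{\big(4\re(\nabla\xi,\star\Phi)\big)^2}{4\|\nabla\xi\|_k^2}\geq-4\|(\star\Phi)_{\mathrm{ex}}\|_k^2=-4\|\Phi_{\mathrm{coex}}\|_k^2.\]
Thus $\mL F\geq4\|\Phi_{\mathrm{harm}}\|_k^2$, and the right side is $2|v|^2$ at $k=0$. Finally $\partial F(Y)=2(a,\Phi_{\mathrm{harm}})$, so \eqref{F3} follows from Cauchy--Schwarz.
\end{proof}

\begin{lem}\label{envelope}
Let $B\subset\bC^n$ be a ball, and let $w$ be a $C^2$ function on $B\times(S^2\setminus\{\text{poles}\})$ that is nonnegative on the equator. Suppose that $\sup_{|k|\leq k_0}w$ converges uniformly, as $k_0\to1$, to a bounded function $\overline w$ on $B$. Put $w_\delta=w-\delta Q$. Suppose that for all small $\delta>0$,
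\begin{equation}\label{sqrt}
|\partial w_\delta(Y)|^2\leq2w_\delta\,\ddb w_\delta(Y)
\end{equation}
at every point $(z,s)$ such that $s$ maximizes $w_\delta(z,\cdot)$. Then $\sqrt{\overline w}$ is continuous and psh.
\end{lem}
\begin{proof}
Since $Q\to\infty$ at the poles, $\sup_sw_\delta$ is attained, continuous and at least $\delta$. By \eqref{sqrt}, its square root is touched from below at each point by a $C^2$ function whose Levi form is nonnegative there. So it is psh. As $\delta\to0$, it converges uniformly to $\sqrt{\overline w}$.
\end{proof}

Fix a good point $\rho$ and put $c=E(\rho)$. On $Z^\circ$ define
\[U(z,k)=F(z,k)+cQ(k),\qquad u(z)=\big(\sup_kU(z,k)\big)^{1/2}.\]

\begin{prop}\label{psh}
One has $c=\min_ZE$. The function $u$ is continuous and psh, and vanishes at all good points. For every $k_0\in(0,1)$,
\begin{equation}\label{growth}
E-c\leq u^2\leq k_0^{-1}\big(E+cQ(k_0)\big).
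\end{equation}
Near $\rho$ one has $\ddb U(Y)\geq c_0|Y|^2$, with $c_0>0$ independent of $k$.
\end{prop}
\begin{proof}
Let $A\subset M^s_{\mathrm{Hod}}$ be the Bia{\l}ynicki-Birula attracting set of the component of $\mV\cap M^s$ through $\rho$. It is a locally closed subvariety, and the action extends to a morphism $\mathbb A^1\times A\to A$. On $\mV$ one has $x_\lambda(z)=z$. So the fiber $A_1$ over $\lambda=1$ contains $Z\cap\mV$ near $\rho$. This set is maximally totally real in $Z$, so $A_1$ contains a neighborhood of $\rho$ in $Z$. By analytic continuation, $Z^\circ$ lies in the closure of $A_1$, and a dense open subset of it lies in $A_1$. On that subset $E(x_\lambda(z))\to c$ as $\lambda\to0$. The conjugate curve gives the same statement as $\lambda\to\infty$.

Let $m(z,k)$ denote either side of \eqref{F1}. Then $\partial_km=-k\mL F\leq0$ for $k\geq0$. So $m\geq c$ on a dense set, hence on all of $Z^\circ$. At $k=0$ this says that $c=\min_ZE$, so $c$ does not depend on $\rho$. Moreover
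\[U-k\partial_kU=\frac{m-c}{1-k^2}\geq0,\]
so $U/k$ is nonincreasing on $(0,1)$. It follows that
\[\sup_{|k|\leq k_0}U\leq u^2\leq k_0^{-1}\sup_{|k|\leq k_0}U.\]
This gives \eqref{growth} and the convergence required in Lemma \ref{envelope}. At a good point $m=c$, so $U$ is both linear and even in $k$, hence zero.

At a maximum of $w_\delta=U-\delta Q$ over the sphere, $\mL F=\mL w_\delta\leq2w_\delta$. So \eqref{F3} implies \eqref{sqrt}, and $u$ is psh.

For $z\in Z$ near $\rho$, the maps $x_\lambda(z)$ and $x_{1/\lambda}(z)$ extend smoothly to $\lambda=0$. The limits are holomorphic for $I$ and $-I$ respectively, and both are the identity on $Z\cap\mV$. For $Y_1,Y_2\in T_\rho(Z\cap\mV)$, their differentials therefore send $Y_1+JY_2$ to $Y_1\pm IY_2$. So the form \eqref{F2} is positive definite on $T_\rho Z$ for $\lambda=0$ as well as for $0<\lambda\leq1$. The last claim follows by compactness.
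\end{proof}

\subsection{A height}
We next approximate $\sqrt E$ by Green functions of nef arithmetic divisors. The proof of positivity uses the Harder--Narasimhan filtration as a test for semistability, an idea we take from Faltings--W\"ustholz \cite{FW94}. See \cite{RS15} for a related positivity theorem.

Let $N$ be a Hermitian vector bundle over the ring of integers of a number field $L$, and let $N^{\geq s}$ be its Harder--Narasimhan filtration, indexed by slopes. For $0\neq x\in N_L$, put $\|x\|_0=e^{-s}$, where $s$ is maximal with $x\in N_L^{\geq s}$. This is a norm for the trivial absolute value.

\begin{lem}\label{slope}
Let $N,N'$ be Hermitian bundles of rank $r$, and let $A(\tau)$ be an isomorphism between them over $L((\tau))$. Let $\phi$ be the leading coefficient of $\wedge^iA(\tau)$. Then the operator norms satisfy $\sum_\nu\log\|\phi\|_\nu\geq\log\|\phi\|_0$, with equality if $i=r$.
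\end{lem}
\begin{proof}
For $i=r$, both sides equal $\widehat\deg N-\widehat\deg N'$.

In general, by the Cartan decomposition, we may multiply $A$ by a power of $\tau$ so that $\wedge^iA$ has the largest pole order among all $\wedge^jA$. Let $\Gamma\subset N_L\oplus N'_L$ be the limit of the graph of $A$, and let $\xi$ be its Pl\"ucker vector. The component $\xi_i\in\wedge^{r-i}N\otimes\wedge^iN'$ is $\phi$ times a generator of $\det N_L$. So it suffices to prove the inequality for $\xi_i$.

Let $p,q$ be the two projections of $\Gamma$. At each place, choose a basis $e_1,\dots,e_r$ of $\Gamma$ with wedge product $\xi$, orthogonal for both seminorms $\|p\cdot\|_\nu$ and $\|q\cdot\|_\nu$. Order it so that the ratios $\|qe_l\|_\nu/\|pe_l\|_\nu$ decrease. After rescaling the norms of $N'$ at finitely many places, the first $i$ ratios are at least $1$ and the others are at most $1$. The rescaling changes both sides of the inequality by the same amount.

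Give $\Gamma$ the norms for which the $e_l$ are orthogonal, of length $\max(\|pe_l\|_\nu,\|qe_l\|_\nu)$. Then $p$ and $q$ have norm at most $1$, and $\|\xi_i\|_\nu=\prod_l\|e_l\|_\nu$. Hence $\sum_\nu\log\|\xi_i\|_\nu=-\widehat\deg\Gamma$.

Filter $\Gamma$ by its intersections with $N^{\geq s}\oplus N'^{\geq s}$, and refine each graded piece by the kernel of the first projection. Each resulting piece injects, with norm at most $1$, into a semistable bundle of slope $s$. So it has slope at most $s$. Summing gives $\widehat\deg\Gamma\leq-\log\|\xi\|_0\leq-\log\|\xi_i\|_0$.
\end{proof}

\begin{prop}\label{height}
Let $K\subset M(\bC)$ be compact and let $\eps>0$. There are a flat projective $\bZ$-scheme $\overline M$ compactifying $M$, an ample effective $\bQ$-Cartier divisor $\mathcal D$ whose generic fiber has support $\overline M_\bQ\setminus M$, and a continuous semipositive metric $\|1\|=e^{-g}$ on $\mathcal O(\mathcal D)$, such that:
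\begin{enumerate}
\item $g\leq\sqrt E+\eps$ on $K$, and $g\geq(1+\delta)\sqrt E$ on $M(\bC)$ for some $\delta>0$;
\item the closures of special points are disjoint from $\mathcal D$;
\item the $\mathcal D$-degree of the closure of $Z$ is bounded independently of $K$ and $\eps$;
\item every point of $\overline M(\overline\bQ)$ has nonnegative height.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Discretization.} Give $C$ the flat cone metric of a holomorphic $1$-form, and choose an acute triangulation \cite{BZ60}. Subdivide each triangle into $4^j$ similar triangles. Give each edge $e$ the weight $w_e=\frac12(\cot\alpha+\cot\alpha')>0$, where $\alpha,\alpha'$ are the opposite angles.

Let $H$ and $G$ be the products of general linear groups indexed by the edges and by the vertices. Parallel transport embeds $M$ in $H/\!\!/G$. For $A\in H$, let $\kappa(A)=(\kappa(A_e))_e$ be the decreasing vectors of logarithmic singular values, and put $\|\kappa\|^2=\sum w_e|\kappa(A_e)|^2$. Define $E_j=\inf_{\gamma\in G(\bC)}\|\kappa(\gamma A)\|^2$, an upper semicontinuous function on $M(\bC)$.

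An affine map from a triangle with angles $\alpha_l$ to a Euclidean triangle with corresponding opposite sides $\ell_l$ has energy $\frac12\sum\ell_l^2\cot\alpha_l$. By Reshetnyak's theorem \cite{Res68}, a geodesic triangle in a CAT(0) space is filled by a $1$-Lipschitz map from its comparison triangle. Filling all triangles in this way gives $E\leq E_{j+1}\leq E_j$. For a smooth equivariant map that is constant near the cone points, the discrete energies converge to the energy. Such maps approximate the harmonic map in energy. So $E_j$ decreases to $E$, uniformly on $K$ by Dini's theorem. By (H1), $E_j\leq E_0=O(E)$.

\emph{The divisor.} Let $\pi=\bigoplus\pi_\chi$ be the sum of the irreducible representations of $H$ whose highest weight $\chi$ has dual norm at most $m$. Give each an invariant lattice and a unitarily invariant Hermitian norm. At every place, the operator norms satisfy
\begin{equation}\label{cartan}
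\log\|\pi_\chi(A)\|=\langle\chi,\kappa(A)\rangle=\sum_{e,i}n_{e,i}\log\|\wedge^iA_e\|,
\end{equation}
where the integers $n_{e,i}$ are nonnegative except possibly for the top exterior powers.

Apply (A1) to $\mathsf H=\bigoplus\End(\pi_\chi)$ with the Hilbert--Schmidt norm. The trivial representation gives an invariant coordinate $x_0$. For large $m$, the map $\pi$ embeds $M$ as a closed subvariety of the chart $x_0\neq0$ of $\mathbb P(\mathsf H)/\!\!/G$. Let $\overline M$ be its closure. For a small rational $\delta>0$, put
\[\mathcal D=\frac{1+2\delta}m\operatorname{div}(x_0),\qquad g=\frac{1+2\delta}m\inf_\gamma\log\|\pi(\gamma A)\|.\]
Since $\dim\pi$ grows polynomially in $m$, formula \eqref{cartan} gives
\[\big(1-O(1/m)\big)\sqrt{E_j}\leq\frac g{1+2\delta}\leq\sqrt{E_j}+O\Big(\frac{\log m}m\Big).\]
Choosing first $\delta$, then $j$, then $m$ gives (1). A special point is represented by some $A\in H(\overline\bZ)$, which gives (2).

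We have $\sqrt E\leq g\leq C_1\sqrt E+O(1)$, with $C_1$ independent of the choices. So on a common compactification of $Z$ one has $\mathcal D\leq C_1\mathcal D_0$, where $\mathcal D_0$ comes from one fixed choice. Both divisors are nef, and (3) follows.

\emph{Positivity.} Points of $M$ have nonnegative height, because $\mathcal D$ is effective and $g\geq0$. A boundary point is the image of a semistable vector $T=(T_\chi)$ that is the leading coefficient of $\pi(A(\tau))$, for an arc $A(\tau)\in H(L((\tau)))$ over a number field $L$. By (A1), after enlarging $L$, it suffices to prove that $\sum_\nu\log\|T\|_\nu\geq0$ when the norms are computed from arbitrary Hermitian $\mathcal O_L$-bundles placed at the vertices.

These bundles also define the norms $\|\cdot\|_0$. Some invariant homogeneous polynomial is nonzero at $T$. In bases adapted to the Harder--Narasimhan filtrations, all its monomials have weight zero. So $\|T_\chi\|_0\geq1$ for some $\chi$.

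Let $\phi_{e,i}$ be the leading coefficient of $\wedge^iA_e(\tau)$. By the Cartan decomposition, we may assume that $A(\tau)=A_1\tau^aA_2$ with $A_1,A_2$ constant, since this does not change the leading coefficients. Letting $|\tau|\to0$ in \eqref{cartan} gives $\log\|T_\chi\|=\sum n_{e,i}\log\|\phi_{e,i}\|$ at every place. The same holds for $\|\cdot\|_0$, by extending scalars to $L((\tau))$. Lemma \ref{slope} now gives
\[\sum_\nu\log\|T\|_\nu\geq\sum_\nu\log\|T_\chi\|_\nu\geq\log\|T_\chi\|_0\geq0.\qedhere\]
\end{proof}

\subsection{The case of equality}

\begin{prop}\label{maximal}
One has $(dd^cu)^n=0$ on $\Omega=\{z\in Z^\circ:u(z)>0\}$.
\end{prop}
\begin{proof}
We work on all conjugates of $Z$ at once, each with its own $c$ and $u$. Fix $\eta>0$. By \eqref{growth}, for all large $R$ one has $u+\eta>\sqrt E+\eta/2$ on $\{E\geq R\}$. Apply Proposition \ref{height} with $K=\{E\leq R+1\}$ and $\eps=\eta/2$. Put
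\[g'=u+\eta\ \text{ on }\{E<R+1\},\qquad g'=\max(u+\eta,g)\ \text{ on }\{E>R\}.\]
The two definitions agree on the overlap. So $g'$ is psh and positive, and it equals $\eta$ at the good points. By \eqref{growth} with $k_0$ close to $1$, it equals $g$ when $E$ is large.

Let $\mathcal Z$ be the normalization of the closure in $\overline M$ of the union of the conjugates. Then $g'$ defines a bounded psh metric on the ample $\bQ$-line bundle $\mathcal O(\mathcal D)$ over $\mathcal Z(\bC)$. By \cite[Corollary C]{CGZ13}, it is the decreasing limit of functions $g_l$ defining smooth semipositive metrics. We may take them invariant under complex conjugation. Call the resulting Hermitian bundles $\overline L_l$.

All points have nonnegative $\overline L_l$-height. Off the boundary this holds because $g_l\geq0$, and on the boundary it follows from Proposition \ref{height}(4). The heights of the points $z_i$ tend to $\int g_l\,d\mu$, by Proposition \ref{height}(2) and Lemma \ref{good}. By the induction formula, $\overline L_l^{\,n+1}$ is the sum of the height of the effective cycle $\mathcal D$ and the integral below. So (A2) gives
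\[\int_{\mathcal Z(\bC)}g_l\,(dd^cg_l)^n\leq\overline L_l^{\,n+1}\leq C_2\int g_l\,d\mu,\]
where $C_2$ is independent of $\eta$, $R$ and $l$ by Proposition \ref{height}(3).

The right side tends to $C_2\eta$. By the Bedford--Taylor convergence theorem, the integral of $u\,(dd^cu)^n$ over $Z^\circ\cap\{E<R\}$ is at most $C_2\eta$. Let $R\to\infty$ and then $\eta\to0$.
\end{proof}

\begin{prop}\label{tangent}
On $Z^\circ$ one has $u^2=E-c$. The vector field $v$ is tangent to $Z^\circ$, with $|v|=u$ and $\|\Phi-a_v\|^2=c$.
\end{prop}
\begin{proof}
We first show that $U$ is independent of $k$, by a version of Hopf's maximum principle. Suppose not. By analyticity, there is $z_0\in\Omega$ close to $\rho$ at which $U(z_0,\cdot)$ is not constant. Choose a small ball $B\Subset\Omega$ centered at $z_0$, an open disc $O\subset S^2$ and $\delta_0>0$ such that $U<u^2-\delta_0$ on $B\times O$. Choose a smooth function $f$ on $S^2$ whose critical points all lie in $O$. Put
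\[\chi(z,s)=\exp\big(\alpha(f(s)-A|z-z_0|^2)\big),\qquad w=U+\eps\chi.\]
Here $A$ is fixed so large that $\min\chi(z_0,\cdot)\geq e^\alpha\max_{\partial B\times S^2}\chi$. We take $\alpha$ large, then $\eps$ small, then $\delta$ small.

A maximum point of $w_\delta(z,\cdot)$ lies outside $O$. There $w_\delta$ lies between two fixed positive constants, and $\mL\chi\geq c_1\alpha^2\chi$ with $c_1>0$. Hence $\mL U\leq2w_\delta-c_1\eps\alpha^2\chi$. We also have $|\partial\chi(Y)|\leq O(\alpha)\chi|Y|$ and $\ddb\chi(Y)\geq-O(\alpha)\chi|Y|^2$. Put $q=\ddb U(Y)$, so that $q\geq c_0|Y|^2$. By \eqref{F3},
\[|\partial w_\delta(Y)|\leq\sqrt{2w_\delta q}\,\big(1-c_2\eps\alpha^2\chi+O(\eps\alpha\chi)\big),\qquad\ddb w_\delta(Y)\geq q\big(1-O(\eps\alpha\chi)\big),\]
with $c_2>0$. So \eqref{sqrt} holds for large $\alpha$, and $\sqrt{\overline w}$ is psh.

On the other hand, $\eps\min_s\chi\leq\overline w-u^2\leq\eps\max_s\chi$. For large $\alpha$, the function $\sqrt{\overline w}-u$ is therefore larger at $z_0$ than anywhere on $\partial B$. This contradicts Proposition \ref{maximal} and the comparison principle.

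Thus $u^2=U=E-c$ and $\mL F=2u^2$. At each point of $\Omega$, the Levi form of $u$ has a null vector $Y\neq0$. For this vector,
\[u^2|Y|^2=|\partial E(Y)|^2=|\langle a_Y,a_v\rangle|^2\leq|v|^2|Y|^2\leq u^2|Y|^2,\]
where the last step uses $\mL F(z,0)\geq2|v|^2$. So $|v|=u$, and $v$ is a complex multiple of $Y$. The set $\Omega$ is dense because $E$ is strictly psh. Finally $\|\Phi-a_v\|^2=E-|v|^2=c$.
\end{proof}

As $v$ is real analytic on $M^s$, the flow $\varphi_t$ preserves $Z\cap M^s$. It also preserves the smooth locus, since a complex analytic set that is a smooth real submanifold is nonsingular. By continuity, $\varphi_t$ preserves $Z$, and $u=\sqrt{E-c}$ satisfies $u\circ\varphi_t=tu$ on all of $Z$. By (H1), it follows that
\[Z\cap\mV=\{u=0\}.\]

\subsection{Flatness}
The first two lemmas follow the theory of Grauert tubes of Lempert--Sz\H{o}ke \cite{LS91}.

Since $u^2$ is a K\"ahler potential and $v=\frac12\grad u^2$, one has $\varphi_t^*\omega=t\omega$ on $Z^\circ$. The field $-Jv$ is, up to sign, the Hamiltonian field of $u^2/2$. Call $z\in\Omega$ \emph{complete} if its trajectory under $-Jv$ exists in $\Omega$ for all time. For $w=x+iy$ in the upper half plane, put $\Psi_w=\varphi_y\circ\exp(-xJv)$. From $[v,Jv]=Jv$ we get $\partial_y\Psi_w=v/y$ and $\partial_x\Psi_w=-Jv/y$. So $\Psi_w(z)$ is holomorphic in $w$, and
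\[u\circ\Psi_w=yu,\qquad\Psi_w^*\omega=y\omega.\]

\begin{lem}\label{complete}
The sets $Z^\circ\cap\{u\leq R\}$ have finite volume, and almost every point of $\Omega$ is complete.
\end{lem}
\begin{proof}
Choose a nonzero regular function $f$ on $Z$ that vanishes on $Z\setminus Z^\circ$, with $|f|<e^{-1}$ on $\{u\leq R+1\}$. Put $\ell=\log(-\log|f|)$. Then $-\ell$ is psh, and $-dd^c\ell=d\ell\wedge d^c\ell$ where $f\neq0$. The potential $E$ is locally bounded. So the Chern--Levine--Nirenberg inequalities, applied on a resolution of $Z$, show that $1+|d\ell|^2$ is integrable on $\{u\leq R\}$.

The flow of $-Jv$ preserves $u$ and the volume, and has speed $u$. By Fubini's theorem, $\ell$ stays bounded in bounded time along almost every trajectory. Such a trajectory stays in a compact subset of $\Omega$ in bounded time.
\end{proof}

\begin{lem}\label{monotone}
Let $Y\neq0$ be a tangent vector at $z\in\Omega$, and put $N(t)=|d\varphi_tY|^2$. Then $N(t)$ is nondecreasing and $N(t)/t^2$ is nonincreasing. If $z$ is complete, then $t^2\big(1/N(t)-1/N(\infty)\big)$ is nondecreasing.
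\end{lem}
\begin{proof}
By continuity we may assume that $z$ is complete. Choose a symplectic basis $\xi_j,\eta_j$ of $T_zZ$ with $\xi_1=Y$. Its images under $d\Psi_w$ depend holomorphically on $w$. The images of the $\xi_j$ span a Lagrangian subspace, so they form a complex basis. Write $d\Psi_w\eta_j=\sum_l\tau_{jl}(w)\,d\Psi_w\xi_l$, with $\tau$ holomorphic.

From $\Psi_w^*\omega=y\omega$, the Gram matrix of the vectors $d\Psi_w\xi_j$ is $y(\im\tau)^{-1}$. Hence $t/N(t)$ is the infimum at $w=it$ of the positive harmonic functions $h=\im\tau(e,e)$, taken over $e\in\bR^n$ with $e_1=1$.

For a nonnegative harmonic function $h$ on the half plane, Harnack's inequality says that $h(it)/t$ is nonincreasing and $t\,h(it)$ is nondecreasing. This gives the first two claims. Each of our functions satisfies $h(it)\geq t/N(\infty)$. So $h-y/N(\infty)$ is nonnegative by the Herglotz representation, and applying Harnack's inequality to it gives the third.
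\end{proof}

\begin{prop}\label{flat}
The K\"ahler manifold $Z^\circ$ is flat.
\end{prop}
\begin{proof}
\emph{Periods.} Divide the Hitchin base into finitely many smooth strata, over each of which the reduced spectral curves have a simultaneous normalization $\Sigma$ and constant multiplicities. Choose a small ball $B\Subset\Omega$ close to $\rho$ that maps into one stratum, and let $\mathcal C=\bigcup_{t>0}\varphi_tB$.

Consider the class in $H^1(\Sigma,\bC)$ of the tautological form. Its derivative along a nonzero tangent vector to the stratum is the class of a nonzero holomorphic form, namely the contraction of the symplectic form of $T^*C$ with the variation of the curve. So the real periods define an immersion of the stratum.

Let $\alpha$ be a closed real $1$-form on $\Sigma$, supported away from the fibers over which distinct eigenvalues collide. Such forms represent all of $H^1(\Sigma,\bR)$. Near the support of $\alpha$, projection to $C$ identifies the spectral curves of all points of $\mathcal C$. There the pullback of $V$ has a projector $P$ onto the tautological generalized eigenspace of $\theta$. Define a function on $\mathcal C$ by
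\[b=2\re\int_\Sigma\alpha\wedge\tr(P\theta).\]
Up to multiplicities, these functions are the real periods, and $b\circ\varphi_t=tb$.

The difference between $|\theta|^2$ and the sum of the squared moduli of the eigenvalues is $O(|[\theta,\theta^*]|)$. By (H1), the function $u^2=\lim t^{-2}E\circ\varphi_t$ is therefore twice the squared $L^2$ norm of the tautological form, counted with multiplicities. This is a smooth function on the stratum. So $du$ lies in the span of the forms $db$.

\emph{The form $\beta=db\circ J$ is almost closed.} All estimates below hold on $\varphi_tB$ for $t\geq1$. The harmonic metrics give a connection $\tilde\nabla$ on the family of bundles over $C\times\mathcal C$, defined locally on $\mathcal C$. It is $\nabla$ along $C$ and unitary along $\mathcal C$, and its mixed curvature in the direction $Y$ is $a_Y$. In particular $\tilde\nabla_Y\theta=\frac12(a_Y+a_Y^*)'$. By (H4) and the contour integral for $P$, we have $|\tilde\nabla_YP|=O(|a_Y|)$.

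The form $\tr(P\tilde\nabla^2)+\tr(P\,\tilde\nabla P\wedge\tilde\nabla P)$ is closed, being the curvature of the determinant of the image of $P$. Integrating it against $\alpha$ and using (H4), we get a closed $1$-form $\varpi$ on $\mathcal C$ with
\[\varpi(Y)=\int_\Sigma\alpha\wedge\tr(Pa_Y)+O(e^{-\eps t}|Y|).\]
Since $P$ is Hermitian up to $O(e^{-\eps t})$, we also have
\[db(Y)=2\re\int_\Sigma\alpha\wedge\tr(P\tilde\nabla_Y\theta)=\re\int_\Sigma\alpha\wedge\tr(Pa_Y)+O(e^{-\eps t}|Y|).\]
Replacing $Y$ by $JY$ gives
\begin{equation}\label{closed}
\beta=-\im\varpi+O(e^{-\eps t}).
\end{equation}
The Hermitian part of $a_{Jv}=ia_v$ equals that of $i(a_v-\Phi)$, so it has norm at most $\sqrt c$. Thus $\beta(v)=db(Jv)$ is bounded as $t\to\infty$. It is homogeneous of degree $2$ under $\varphi_t$, so $\beta(v)=0$.

\emph{The functions $b$ are pluriharmonic.} Let $\xi=J\grad b$, so that $\xi$ is dual to $-\beta$ under the metric. It is invariant under $\varphi_t$, because $b$ and $\omega$ both have degree $1$. Put $N(t)=|\xi|^2\circ\varphi_t$.

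Let $\sigma\subset B$ be a segment of a nonconstant trajectory of $\xi$, almost all of whose points are complete. Then $\int_\sigma N(t)=-\int_{\varphi_t\sigma}\beta$. Apply Stokes' theorem to $\varpi$ on the strip swept out by $\sigma$. Lengths grow at most linearly, by Lemma \ref{monotone}. So \eqref{closed} and $\beta(v)=0$ give
\[\int_\sigma\big(N(\infty)-N(t)\big)=O(e^{-\eps t/2}).\]
On the other hand, Lemma \ref{monotone} gives
\[N(\infty)-N(t)\geq\frac{N(1)^2}{t^2}\Big(\frac1{N(1)}-\frac1{N(\infty)}\Big)\]
at complete points. Hence $N(\infty)=N(1)$ almost everywhere on $\sigma$. By Lemma \ref{complete} and continuity, $N(t)$ is constant for $t\geq1$ at every point of $B$.

The pullback of the metric by $\varphi_t$ is nondecreasing in $t$, and we have shown that it is constant on $(\xi,\xi)$. So it is constant on $(\xi,\cdot)$, which means that $\varphi_t^*\beta=\beta$. For a loop $\gamma\subset B$, \eqref{closed} now gives $\int_\gamma\beta=\int_{\varphi_t\gamma}\beta\to0$. Thus $\beta$ is closed and $b$ is pluriharmonic on $B$. The argument applies equally to each $\varphi_tB$, so this holds on $\mathcal C$.

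\emph{The curvature vanishes.} After shrinking $B$, choose $b_1,\dots,b_m$ whose differentials form a basis of the span of all the $db$. Then $u^2=\mathsf G(b_1,\dots,b_m)$, with $\mathsf G$ homogeneous of degree $2$. Since $u^2$ is strictly psh and the $b_j$ are pluriharmonic, the forms $\partial b_j$ span the cotangent space. So $m\geq n$. The Poisson brackets $\omega(\xi_j,\xi_l)$ are homogeneous of degree $1$ and bounded along orbits, hence zero. So $m\leq n$.

Thus $b_j=\im w_j$ for local holomorphic coordinates $w_j$, and the metric is a constant multiple of the Hessian of $\mathsf G$ at $\im w$. That Hessian is homogeneous of degree $0$. So the germ of $Z^\circ$ at $\varphi_tz$ is isometric to the germ at $z$ dilated by $t$, and the norm of the curvature at $\varphi_tz$ is $t^{-2}$ times its norm at $z$.

The path $(\varphi_tz)_{0<t\leq1}$ has length $u(z)$. For $z$ close to $\rho$, it stays in a compact subset of $Z^\circ$, where the curvature is bounded. So the curvature vanishes on $B$, and on all of $Z^\circ$ by analyticity.
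\end{proof}

\subsection{The torus}

\begin{proof}[Proof of Theorem \ref{curve}]
Choose flat unitary coordinates near $\rho$. Since $|\grad u|=1$ on $\Omega$, the function $u$ is the distance to the Lagrangian submanifold $Z\cap\mV$ near $\rho$. In terms of the principal curvatures $\kappa_j$ of this submanifold,
\[\Delta(u^2/2)=n-\sum_j\frac{u\kappa_j}{1-u\kappa_j}.\]
The left side equals $n$, because $u^2$ is a K\"ahler potential. So all the $\kappa_j$ vanish. We obtain a local holomorphic isometry $\psi\colon(\bC^n,0)\to(Z^\circ,\rho)$ with $u\circ\psi=|\im w|$. In these coordinates $\Psi_\zeta(\psi(x+ie))=\psi(x+\zeta e)$, for $x,e\in\bR^n$ and $\im\zeta>0$.

\emph{The map $\psi$ is entire.} The coordinate ring of $Z$ is generated by the functions $\tr\gamma+\tr\gamma^{-1}$ and $i(\tr\gamma-\tr\gamma^{-1})$. They are real on $\mV$, since a VHS preserves a Hermitian form. Let $f$ be one of them.

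If $\psi(x+ie)$ is complete, then $f(\psi(x+\zeta e))$ extends holomorphically to $\im\zeta>0$. Its imaginary part tends to zero with $\im\zeta$, because $u$ is proper and $\{u=0\}\subset\mV$. By Schwarz reflection it extends to an entire function, and by (H1) this function is bounded by $C_fe^{C_f|e||\zeta|}$.

By Lemma \ref{complete} and Fubini's theorem, after a small real translation this holds for $x=0$ and almost every small $e$. By Cauchy's estimates, the degree $j$ term of the Taylor series of $f\circ\psi$ is then at most $C_f(3C_f|e|/j)^j$ on real vectors $e$. The same bound holds on complex vectors with a larger constant. So $\psi$ extends to a holomorphic map $\bC^n\to Z$.

The set $\psi^{-1}(Z^\circ)$ is connected and dense. By analytic continuation, $\psi$ is a local isometry on it and the two formulas of the theorem hold there. They hold everywhere by continuity.

\emph{The map $\psi$ is periodic.} Let $\Gamma$ be the group of $\gamma\in\bR^n\rtimes O(n)$ with $\psi\circ\gamma=\psi$. Suppose that $\psi(w)=\psi(w')\in Z^\circ$. The resulting local isometry taking $w$ to $w'$ is an affine unitary map preserving $|\im w|$, so it lies in $\Gamma$. Hence $\Gamma$ is discrete, and $\psi^{-1}(Z^\circ)/\Gamma$ is isometric to an open subset of $Z^\circ$.

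By Lemma \ref{complete}, the quotient $\{|\im w|\leq1\}/\Gamma$ has finite volume. So $\bR^n/\Gamma$ has finite volume, and by Bieberbach's theorem $\Gamma$ contains a lattice $\Lambda$ of translations.

On $\bC^n/\Lambda\cong(\bC^*)^n$, each function $f\circ\psi$ has polynomial growth by (H1). It is therefore a Laurent polynomial, and $\psi$ is a morphism. It is proper because $E\circ\psi=c+|\im w|^2$. A proper morphism of affine varieties is finite, and this one is surjective because $\dim Z=n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{big}]
(1) Let $Z$ be a component of the closure, and suppose that it contains a virtually abelian point $z$. On a finite cover of $X$, the local system $z$ is a sum of characters. So the point $\lim_{t\to0}\varphi_tz$, which lies in $Z$ by Theorem \ref{main}, is unitary. By the same theorem, every VHS in $Z$ is unitary.

Every Galois conjugate of $Z$ also contains a virtually abelian point, so the same conclusion holds for it. A special point of $Z$ is thus integral and unitary under every embedding, so it has finite image. This is a contradiction.

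(2) By Jordan's theorem, a finite subgroup of $\GL_r(\overline{\mathbb F}_p)$ of order prime to $p$ has an abelian subgroup of index at most a constant $j(r)$. Let $\Gamma_0$ be the intersection of the finitely many subgroups of $\pi_1(X)$ of index at most $j(r)$. In the ring generated over $\bZ$ by the trace functions, let $\mathfrak a$ be the ideal generated by
\[\tr(\gamma[\gamma_1,\gamma_2])-\tr\gamma\qquad(\gamma\in\pi_1(X),\ \gamma_1,\gamma_2\in\Gamma_0).\]
Its complex zeros are abelian on $\Gamma_0$. By (1) and the Nullstellensatz, some integer $N\geq1$ is congruent modulo $\mathfrak a$ to a function vanishing at all special points with infinite monodromy. If $(\rho\bmod\mathfrak p)^{\mathrm{ss}}$ has image of order prime to $p$, then evaluation at $\rho$ sends $\mathfrak a$ into $\mathfrak p$. So $p\mid N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nondense}]
The variety $M(X,r)$ is irreducible \cite{Sim94}. It contains the trivial representation. It also contains the $(r-1)$st symmetric power of a uniformizing representation, which is a nonunitary VHS. By Theorem \ref{main}, its special points are not dense.
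\end{proof}

\section{Corollary \ref{big} is false for open varieties}\label{open}
Let $\zeta$ be a primitive $p$th root of unity. Consider the rank two hypergeometric local system on $\mathbb P^1\setminus\{0,1,\infty\}$ whose monodromy group is generated by the companion matrices of $(T-1)^2$ and $(T-\zeta)(T-\zeta^{-1})$. It is of geometric origin, and its monodromy is infinite. Modulo $1-\zeta$, the two generators are equal and unipotent, so the semisimplified reduction is trivial. Since $p$ is arbitrary, an analog of Corollary \ref{big} for open varieties must restrict the local monodromy.

These examples do not contradict the parametrization by tori, since hypergeometric local systems are parametrized by their local eigenvalues.

\section{Some speculations on torsion points}\label{spec}
Theorem \ref{main} determines the shape of $Z$, but does not locate the special points inside $\psi((S^1)^n)$. The rank one case and the classification in \cite{LL23} suggest the following generalization of the Sun--Yang--Zuo conjecture.

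\begin{conj}\label{torsion}
In Theorem \ref{main}, the morphism $\psi$ can be chosen so that the special points of $Z$ are exactly the images of the torsion points.
\end{conj}

Our argument does not prove this. Suppose, for instance, that $Z=\mathbb A^1$ and $\psi(t)=a+t+t^{-1}$. The VHS locus is then an interval of length four, and one would need to show that $a$ is integral. Capacity theory does not decide whether such an interval can contain infinitely many complete sets of conjugate algebraic integers when $a\notin\bZ$; this is the borderline case of Robinson's theorem \cite{Rob62}. We expect that a proof will instead use Hodge theory to embed the compact torus in an abelian variety.

\begin{thebibliography}{KYZ20}
\bibitem[BT82]{BT82} E. Bedford and B. A. Taylor. A new capacity for plurisubharmonic functions. \emph{Acta Math.} 149, 1982.
\bibitem[BW20]{BW20} N. Budur and B. Wang. Absolute sets and the decomposition theorem. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 53, 2020.
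\bibitem[BZ60]{BZ60} Yu. D. Burago and V. A. Zalgaller. Polyhedral embedding of a net. \emph{Vestnik Leningrad. Univ.} 15, 1960.
\bibitem[CGZ13]{CGZ13} D. Coman, V. Guedj and A. Zeriahi. Extension of plurisubharmonic functions with growth control. \emph{J. Reine Angew. Math.} 676, 2013. Numbering as in arXiv:1007.0262.
\bibitem[Cor88]{Cor88} K. Corlette. Flat $G$-bundles with canonical metrics. \emph{J. Differential Geom.} 28, 1988.
\bibitem[Del87]{Del87} P. Deligne. Un th\'eor\`eme de finitude pour la monodromie. In \emph{Discrete groups in geometry and analysis}, Progr. Math. 67, 1987.
\bibitem[Dem]{Dem} J.-P. Demailly. \emph{Complex analytic and differential geometry}. Online book, 2012.
\bibitem[EK23]{EK23} H. Esnault and M. Kerz. Local systems with quasi-unipotent monodromy at infinity are dense. \emph{Israel J. Math.} 257, 2023.
\bibitem[FW94]{FW94} G. Faltings and G. W\"ustholz. Diophantine approximations on projective spaces. \emph{Invent. Math.} 116, 1994.
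\bibitem[Hit87]{Hit87} N. Hitchin. The self-duality equations on a Riemann surface. \emph{Proc. London Math. Soc.} 55, 1987.
\bibitem[Hit02]{Hit02} N. Hitchin. The Wess--Zumino term for a harmonic map. \emph{J. Reine Angew. Math.} 543, 2002.
\bibitem[KYZ20]{KYZ20} R. Krishnamoorthy, J. Yang and K. Zuo. Finiteness of logarithmic crystalline representations. arXiv preprint, 2020.
\bibitem[Lam22]{Lam22} Y. H. J. Lam. Motivic local systems on curves and Maeda's conjecture. arXiv:2211.06120.
\bibitem[LL23]{LL23} Y. H. J. Lam and D. Litt. Geometric local systems on the projective line minus four points. arXiv:2305.11314.
\bibitem[LL24]{LL24} A. Landesman and D. Litt. Geometric local systems on very general curves and isomonodromy. \emph{J. Amer. Math. Soc.} 37, 2024.
\bibitem[LS91]{LS91} L. Lempert and R. Sz\H{o}ke. Global solutions of the homogeneous complex Monge--Amp\`ere equation and complex structures on the tangent bundle of Riemannian manifolds. \emph{Math. Ann.} 290, 1991.
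\bibitem[Lit21]{Lit21} D. Litt. Arithmetic representations of fundamental groups, II: finiteness. \emph{Duke Math. J.} 170, 2021.
\bibitem[Mac14]{Mac14} M. Maculan. Height on GIT quotients and Kempf--Ness theory. arXiv:1411.6786.
\bibitem[Moc09]{Moc09} T. Mochizuki. Kobayashi--Hitchin correspondence for tame harmonic bundles II. \emph{Geom. Topol.} 13, 2009.
\bibitem[Moc16]{Moc16} T. Mochizuki. Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces. \emph{J. Topol.} 9, 2016.
\bibitem[RS15]{RS15} A. Rabindranath and W. Sawin. Positivity of GIT heights of zero-cycles and hyperplane arrangements. arXiv:1507.02630.
\bibitem[Res68]{Res68} Yu. G. Reshetnyak. Inextensible mappings in a space of curvature no greater than $K$. \emph{Siberian Math. J.} 9, 1968.
\bibitem[Rob62]{Rob62} R. M. Robinson. Intervals containing infinitely many sets of conjugate algebraic integers. In \emph{Studies in mathematical analysis and related topics}, Stanford Univ. Press, 1962.
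\bibitem[Sim92]{Sim92} C. Simpson. Higgs bundles and local systems. \emph{Publ. Math. IH\'ES} 75, 1992.
\bibitem[Sim94]{Sim94} C. Simpson. Moduli of representations of the fundamental group of a smooth projective variety II. \emph{Publ. Math. IH\'ES} 80, 1994.
\bibitem[Sim97]{Sim97} C. Simpson. The Hodge filtration on nonabelian cohomology. In \emph{Algebraic geometry, Santa Cruz 1995}, Proc. Sympos. Pure Math. 62, 1997.
\bibitem[Ull98]{Ull98} E. Ullmo. Positivit\'e et discr\'etion des points alg\'ebriques des courbes. \emph{Ann. of Math.} 147, 1998.
\bibitem[VV21]{VV21} F. Vargas Pallete and C. Viana. Isoperimetric interpretation for the renormalized volume of convex co-compact hyperbolic 3-manifolds. arXiv:2105.11540.
\bibitem[YZ23]{YZ23} J. Yang and K. Zuo. Constructing families of abelian varieties of $\GL_2$-type over 4-punctured complex projective line via $p$-adic Hodge theory and Langlands correspondence. arXiv preprint, 2023.
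\bibitem[Zha95]{Zha95} S. Zhang. Positive line bundles on arithmetic varieties. \emph{J. Amer. Math. Soc.} 8, 1995.
\bibitem[Zha96]{Zha96} S. Zhang. Heights and reductions of semi-stable varieties. \emph{Compositio Math.} 104, 1996.
\bibitem[Zha98]{Zha98} S. Zhang. Equidistribution of small points on abelian varieties. \emph{Ann. of Math.} 147, 1998.
\end{thebibliography}
\end{document}
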